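\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ab}{\mathrm{ab}}
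\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cores}{Cores}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title{Points of small degree on fibrations with many non-split fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a fibration into rationally connected varieties over the projective line over a number field. We prove that the fibration method works unconditionally for closed points of degree~$n$ if the non-split fibres lie over points of degree at most~$n$, one point of degree~$n+1$ being also allowed. The number of non-split fibres, the fields that split them and the Brauer groups of the smooth fibres are unrestricted. The arithmetic input is a theorem on locally split values of linear maps, whose proof does not use nilsequences.
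\end{abstract}

\maketitle

\section{Introduction}

For rationally connected varieties over a number field~$k$, the only constraints on rational points are expected to be those imposed by the Brauer group through global reciprocity.

\begin{conj}[Colliot-Th\'el\`ene \cite{CT03}]\label{conj:ct}
If $X$ is a smooth, proper, rationally connected variety over~$k$, then $X(k)$ is dense in $X(\A_k)^{\Br(X)}$.
\end{conj}

In this article, a \emph{fibration} is a dominant morphism $f:X\to\PP^1_k$ from a smooth, proper, irreducible variety, with rationally connected geometric generic fibre. Its \emph{non-split locus} is the finite set of closed points~$m$ such that the $k(m)$-scheme $X_m=f^{-1}(m)$ has no geometrically integral open subset. The \emph{rank} of~$f$ is the sum of the degrees of these points. The fibration method addresses the following problem.

\begin{question}\label{q:fib}
Does Conjecture~\ref{conj:ct} for the smooth fibres of~$f$ imply Conjecture~\ref{conj:ct} for~$X$?
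\end{question}

After work of Harari \cite{Har94}, of Harpaz and Wittenberg \cite{HW16} and of many others, Harpaz, Wei and Wittenberg \cite[Theorem~1.3]{HWW22} answered this positively in rank at most~$2$. They also treated rank~$3$ when the non-split fibres, except possibly one lying over a rational point, are split by quadratic extensions. More is known over~$\Q$. Browning and Schindler \cite{BS19} dealt with a non-split locus made of one rational and one quadratic point. Matthiesen's work \cite{Mat18}, which builds on \cite{BM17}, allows any number of rational points; see \cite[Theorem~9.28]{HW16}. Under restrictions on the splitting fields, one can also use known cases of the homogeneous Schinzel hypothesis. These cover a single cubic point over~$\Q$ \cite[Theorem~7.4]{HWW22}, any number of rational points over any~$k$ (Kai \cite{Kai23}), and any number of rational points together with one imaginary quadratic point over~$\Q$ (Achenjang and Woo \cite{AW26}).

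The analogue of Question~\ref{q:fib} for zero-cycles, on the other hand, was solved for all fibrations in \cite{HW16}. There, one produces a closed point of~$\PP^1_k$ by a device of Salberger \cite{Sal88}, which prescribes the values of its minimal polynomial at all the bad points independently. The degree of this closed point must therefore grow with the rank. Even for conic bundles, the effectivity theorem of Colliot-Th\'el\`ene and Coray \cite{CTC79} only brings the degree down to about half the rank.

We show that the \emph{sum} of the degrees of the non-split points can be replaced with their \emph{maximum}. For $n\geq1$, consider the condition
\begin{itemize}
\item[$(\mathrm D_n)$] every point of the non-split locus of $f$ has degree at most~$n$, with the possible exception of one point of degree~$n+1$.
\end{itemize}
An \emph{adelic point of degree $n$} of $X$ is a family $(F_v,x_v)$, indexed by the places~$v$ of~$k$, where $F_v$ is an \'etale $k_v$-algebra of degree~$n$ and $x_v\in X(F_v)$. It is \emph{orthogonal to $\Br(X)$} if $\sum_v\inv_v\Cores_{F_v/k_v}\alpha(x_v)=0$ for all $\alpha\in\Br(X)$.

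\begin{thm}[see Theorem~\ref{th:fib} and \S\ref{sec:app}]\label{th:main}
Let $f:X\to\PP^1_k$ be a fibration over a number field that satisfies~$(\mathrm D_n)$. Assume that Conjecture~\ref{conj:ct} holds for $X_c$ over $k(c)$ for all closed points~$c$ of degree~$n$ of a Hilbert subset of~$\PP^1_k$.
\begin{enumerate}
\item Let $(F_v,x_v)$ be an adelic point of degree $n$ orthogonal to $\Br(X)$ and let $S$ be a finite set of places. There exist a closed point $x\in X$ of degree~$n$ and, for $v\in S$, isomorphisms $k(x)\otimes_kk_v\simeq F_v$ under which $x$ is arbitrarily close to~$x_v$.
\item If $X(\A_k)^{\Br(X)}\neq\varnothing$, then $X$ has a closed point of degree~$n$.
\item If $X$ is projective, Conjecture~\ref{conj:ct} holds for the smooth proper models of $\Sym^nX$.
\end{enumerate}
\end{thm}

Every fibration satisfies $(\mathrm D_n)$ once $n$ is at least the largest degree of a non-split point. For instance, any number of non-split fibres over quadratic and cubic points is allowed when $n=3$, whatever the fields that split them.

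For $n=1$, the theorem answers Question~\ref{q:fib}, over any number field and for any splitting fields, when the non-split locus consists of rational points and at most one quadratic point. This special case contains the answers to Question~\ref{q:fib} recalled above, including \cite[Theorem~1.3]{HWW22}, apart from those in which the non-split locus is a single cubic point. We do not settle Question~\ref{q:fib} in general.

The arithmetic input is Theorem~\ref{th:split}. It yields a polynomial of degree~$n$ whose values at the non-split points have, outside a finite set, only prime factors that split in a given Galois extension. We look for values that are products of one large prime and of several primes of widely separated polylogarithmic sizes. The smallest prime reduces the counting problem to a bound for a Gowers norm. Each further prime lowers the order of this norm by one, until only the distribution of primes in progressions remains. The separation of scales absorbs the losses at each stage.

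Several ingredients are borrowed. An extra factor was inserted to create bilinear structure by Browning and Heath-Brown \cite{BHB12}. The point of degree $n+1$ is handled with K\'atai's argument \cite{Kat86}, as quadratic norm forms are in \cite{FH17}; see also \cite{GS24,AW26}. Proposition~\ref{prop:concat} rests on the concatenation method of Tao and Ziegler \cite{TZ16}, in the form due to Kuca \cite{Kuc24} and to Kravitz, Kuca and Leng \cite{KKL24}. Proposition~\ref{prop:lower} is modelled on the degree lowering of Peluse and Prendiville \cite{PP24}. The treatment of the Brauer groups of the fibres follows \cite{Har94}, \cite{HW16} and \cite[\S4]{HWW22}.

The two combinatorial propositions are proved in \S\ref{sec:dil} and Theorem~\ref{th:split} in \S\ref{sec:split}. The fibration theorem occupies \S\ref{sec:fib}. In \S\ref{sec:app} we deduce Theorem~\ref{th:main} and give examples.

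\bigskip
\emph{Notation and conventions.}
For a number field $E$, we write $E_\R=E\otimes_\Q\R$, we let $|y|$ be the largest absolute value of a conjugate of $y\in E_\R$, and we let $\Nm$ be the absolute norm. Other real vector spaces carry fixed norms. A function is \emph{$1$-bounded} if its absolute value is at most~$1$. A function on a subset of a vector space is extended by zero. The symbol $\EE$ denotes an average and $\mathcal C$ denotes complex conjugation. As in \cite{HW16,HWW22}, a Hilbert subset of $\PP^1_k$ is the set of points of a dense open subset above which finitely many given connected finite \'etale covers have connected fibres.

\section{Gowers norms of sums of dilates}\label{sec:dil}

\subsection{Box averages}

Let $F$ be a complex function on an abelian group. Put $\Delta_hF(x)=F(x)\overline{F(x+h)}$ and, for a tuple~$h$, put $\Delta_h=\Delta_{h_1}\Delta_{h_2}\cdots$. By a \emph{measure} we mean a finitely supported probability measure. If $\mu$ is a measure, $\tilde\mu$ is the law of the difference of two independent samples from~$\mu$. Given measures $\mu_1,\dots,\mu_t$ with $t\geq1$, set
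\[
F^\square(x)=\EE\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}F(x+h_1^{\omega_1}+\dots+h_t^{\omega_t})\geq0,
\]
where the $h_j^0,h_j^1$ are independent with law~$\mu_j$. For finitely supported $F$, set
\[
[F;\mu_1,\dots,\mu_t]=\sum_xF^\square(x)=\EE_{h_j\sim\tilde\mu_j}\sum_x\Delta_hF(x).
\]
This is symmetric in the $\mu_j$, and
\begin{equation}\label{eq:absorb}
[F;\mu_1,\dots,\mu_t]=\EE_{h\sim\tilde\mu_1}[\Delta_hF;\mu_2,\dots,\mu_t].
\end{equation}
If $\phi_j(h_1,\dots,h_t)$ is $1$-bounded and independent of $h_j$, then $t$ applications of the Cauchy--Schwarz inequality give the usual box inequality
\begin{equation}\label{eq:box}
\Big|\EE_{h_j\sim\mu_j}F(x+h_1+\dots+h_t)\prod_j\phi_j(h)\Big|^{2^t}\leq F^\square(x).
\end{equation}
In particular, let $\phi_j$ be a $1$-bounded function on the group that is invariant under translation by the support of~$\mu_j$. By \eqref{eq:box} and H\"older's inequality,
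\begin{equation}\label{eq:vn}
\Big|\sum_xF(x)\prod_j\phi_j(x)\Big|^{2^t}\leq|B|^{2^t-1}\sum_{x\in B}F^\square(x)
\end{equation}
for any finite set $B$ containing $\mathrm{supp}(F\prod\phi_j)-\sum\mathrm{supp}(\mu_j)$.

For the rest of \S\ref{sec:dil}, fix a number field $E$ of degree~$d$, with ring of integers~$\cO$, and a fractional ideal~$\fa$. For $F$ on $\fa$, we normalise the $2^s$-th power of the Gowers norm at scale $Y\geq1$ as
\[
U_s(F;Y)=Y^{-d(s+1)}\sum_{h\in\fa^s}\sum_{y\in\fa}\Delta_hF(y).
\]
The next lemma is essentially that of \cite{Kuc24,KKL24}.

\begin{lem}\label{lem:onestep}
Let $t\geq0$. Let $F$ be a $1$-bounded function on $\fa$. For $i$ in a finite set, let $\mu_i$ be a measure and $\nu_i$ a list of $t$ measures on~$\fa$. Assume that $F$ and all the measures are supported in $|y|\ll Y$. If $\EE_i[F;\mu_i,\nu_i]=\rho Y^d$, then
\[
\EE_{i,i'}[F;\mu_i*\mu_{i'},\nu_i,\nu_{i'}]\gg\rho^{2^{2t+1}}Y^d.
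\]
\end{lem}

\begin{proof}
We have $[F;\mu_i,\nu_i]=\sum_xF(x)\,\EE_{h\sim\tilde\mu_i}\overline{F(x+h)}D_{i,h}(x)$, where
\[
D_{i,h}(x)=\EE_{k_j^0,k_j^1\sim\nu_{i,j}}\prod_{\omega\neq0}\mathcal C^{|\omega|}\Delta_hF\Big(x+\sum_j\omega_j(k_j^1-k_j^0)\Big).
\]
The Cauchy--Schwarz inequality in $x$ gives
\[
\EE_{i,i'}\EE_{h,h'}\sum_x\overline{F(x+h)}F(x+h')D_{i,h}(x)\overline{D_{i',h'}(x)}\gg\rho^2Y^d.
\]
The function $\overline{F(x+h)}F(x+h')$ is a translate of $\Delta_{h-h'}F$, and $h-h'$ has law $\widetilde{\mu_i*\mu_{i'}}$. This settles the case $t=0$. If $t>0$, expand the two functions~$D$ and translate $x$ by the sum of the $2t$ variables with superscript~$0$. Every factor coming from a~$D$ is then independent of one of these variables. We conclude by \eqref{eq:box}, H\"older's inequality and~\eqref{eq:absorb}.
\end{proof}

\subsection{From directional averages to Gowers norms}

The following set-up is common to the next two propositions. Let $Z$ and $P$ be large real numbers and let $Y=Z/P$. Let $\cP$ be any subset of $\cB=\{p\in\cO;\ |p-P|\leq P/2\}$. For a function $a$ on~$\fa$, put
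\[
Ta(y)=\sum_{p\in\cP}a(y/p).
\]
We assume that $a$ and $Ta$ are $1$-bounded and that $a$ is supported in $|y|\ll Y$. We also assume that $P\leq Z^\gamma$, and we write $\delta=P^{-\gamma}$.

Here $\gamma>0$ is a sufficiently small constant, and $C$ will be a sufficiently large one. Both depend only on~$d$ and on the integer $t$ or $s$ of the statement. The number $P$ is large in terms of~$\gamma$, of the lattices and of the implied constants in the hypotheses. The notation $A\gtrsim B$ means $A\geq\delta^{O(1)}B$, with an exponent independent of~$\gamma$.

\begin{prop}\label{prop:concat}
For each $t\geq1$ there exists $\sigma=\sigma(t,d)\geq2$ with the following property. Let $\Lambda$ be a lattice of rank~$D$ and let $\psi:\Lambda\otimes\Q\to E$ be linear and surjective. Let $w_1,\dots,w_t\in\Lambda$ satisfy $\psi(w_j)\in\fa\setminus\{0\}$ and $|w_j|,|\psi(w_j)|\leq\delta^{-1}$. Let $\phi_j$ be a $1$-bounded function on $\Lambda$ invariant under translation by~$w_j$, and assume that $\prod\phi_j$ is supported in $|x|\ll Z$. Then, uniformly in $\psi$,
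\[
\Big|\sum_{x\in\Lambda}Ta(\psi(x))\prod_j\phi_j(x)\Big|\geq\delta Z^D\quad\Longrightarrow\quad U_\sigma(a;Y)\geq P^{-C}.
\]
\end{prop}

\begin{proof}
Put $p^\#=\Nm(p)/p\in\cO$ and $H=\lfloor\delta ZP^{-d}\rfloor$. Let $\mu_{p,j}$ be the uniform measure on the points $ip^\#\psi(w_j)$ with $1\leq i\leq H$; it is supported in $|y|\ll Y$. For $p\in\cP$, apply \eqref{eq:vn} to $F(x)=a(\psi(x)/p)$ and to the uniform measures on the points $i\Nm(p)w_j$. A fibre of $\psi$ contains $O(Z^{D-d})$ points of $\Lambda$ with $|x|\ll Z$. We can therefore take $|B|\ll Z^{D-d}Y^d$, and then $\sum_BF^\square\ll Z^{D-d}[a;\mu_{p,1},\dots,\mu_{p,t}]$. Summing over~$p$, we find
\begin{equation}\label{eq:start}
\EE_{p\in\cB}[a;\mu_{p,1},\dots,\mu_{p,t}]\gtrsim Y^d.
\end{equation}

Consider, more generally, lists of measures that depend on finitely many independent variables $p_\alpha\in\cB$. Each entry is to be a convolution of measures $\mu_{p_\alpha,j}$ with a common~$j$, repetitions being allowed. The \emph{size} of an entry is the number of distinct variables it involves. Call a list \emph{large} if the average of $[a;\text{list}]$ is $\gtrsim Y^d$.

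Given a large list, choose an entry and a variable $p_\alpha$ in it. Absorb the entries not involving $p_\alpha$ into the function by~\eqref{eq:absorb}, apply Lemma~\ref{lem:onestep} with $i=p_\alpha$, and use Jensen's inequality. We obtain a large list with one new variable~$p_{\alpha'}$. The chosen entry has grown in size. Each other entry involving $p_\alpha$ is kept and acquires a copy with $p_{\alpha'}$ in place of~$p_\alpha$. The remaining entries are untouched.

We claim that any $\nu$ marked entries involving $p_\alpha$ can be replaced, together with all their copies, by entries of larger size, in finitely many such operations that do not touch the entries not involving~$p_\alpha$. Indeed, one operation on a marked entry leaves $\nu-1$ marked entries involving $p_\alpha$ but not~$p_{\alpha'}$, and $\nu-1$ marked copies involving $p_{\alpha'}$ but not~$p_\alpha$. By induction on~$\nu$ we can treat the first group, which leaves the second one untouched, and then treat the second. No operation decreases a size. Applying the claim to each variable of a list in turn thus raises the minimal size. Starting from~\eqref{eq:start}, after a number of operations depending only on $t$ and~$d$ we reach a large list all of whose entries have size at least~$d$. Let $\sigma-1$ be its length.

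The determinant of $(p_1^\#,\dots,p_d^\#)$ in a basis of~$E$ is a nonzero polynomial in the coordinates of $p_1,\dots,p_d$, as one sees by taking for the $p_i$ the inverses of the elements of a basis. Hence, outside a proportion $O(1/P)$ of the values of the variables, any $d$ of the $p_\alpha^\#$ are linearly independent. As $[a;\text{list}]\ll Y^d$ always, we can fix values with this property such that the resulting measures satisfy $[a;\rho_1,\dots,\rho_{\sigma-1}]\gtrsim Y^d$. Each $\tilde\rho_j$ gives mass at most $H^{-d}$ to each point. By the Cauchy--Schwarz inequality,
\[
[a;\rho_1,\dots,\rho_{\sigma-1}]^2\leq H^{-d(\sigma-1)}\sum_{h\in\fa^{\sigma-1}}\Big|\sum_y\Delta_ha(y)\Big|^2=Y^{2d}(Y/H)^{d(\sigma-1)}U_\sigma(a;Y).
\]
Since $Y/H\leq P^{O(1)}$, the proposition follows.
\end{proof}

\subsection{Lowering the order}

Let $\fa^*$ be the dual of $\fa$ for the trace form. For $\xi$ in the $\cO$-module $E_\R/\fa^*$, let $\|\xi\|$ be the distance from $\xi$ to~$0$. Write $e(\xi y)=\exp(2\pi i\,\mathrm{Tr}(\xi y))$ and $\widehat F(\xi)=\sum_yF(y)e(\xi y)$. Define the major arcs by
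\[
\mathfrak M(Q;Y)=\{\xi;\ \|q\xi\|\leq Q/Y\text{ for some integer }1\leq q\leq Q\}.
\]

\begin{prop}\label{prop:lower}
Let $s\geq0$ and assume that $U_{s+2}(Ta;Z)\geq\delta$.
\begin{enumerate}
\item If $s=0$, then $|\widehat a(\eta)|\geq P^{-C}Y^d$ for some $\eta\in\mathfrak M(P^C;Y)$.
\item If $s\geq1$, then $U_{s+1}(a;Y)\geq P^{-C}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $F=Ta$. Below, $h$ and $k$ run over the tuples in $\fa^s$ with $|h_j|\ll Z$ and $|k_j|\ll Y$. By Parseval's identity,
\[
Z^{d(s+3)}U_{s+2}(F;Z)=\sum_h\int|\widehat{\Delta_hF}|^4\ll Z^{2d}\sum_h\sup|\widehat{\Delta_hF}|.
\]
So there are frequencies $\xi(h)$ and a $1$-bounded function $b$, supported in $|h|\ll Z$, with $\sum_hb(h)\widehat{\Delta_hF}(\xi(h))\gtrsim Z^{d(s+1)}$. Expanding the unshifted factor of $\Delta_hF$, we get
\[
P^{-d}\sum_{p\in\cP}\Big|\sum_{y,h}a(y)b(h)e(\xi(h)py)\prod_{\omega\neq0}\mathcal C^{|\omega|}F(py+\omega\cdot h)\Big|\gtrsim Y^dZ^{ds}.
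\]
A factor with $\omega_j=1$ is invariant under the translations $(y,h_j)\mapsto(y+k_j,h_j-pk_j)$. Apply \eqref{eq:vn} on $\fa^{1+s}$ with the uniform measures on these translations for $|k_j|\leq Y$; if $s=0$, do nothing. The result is
\begin{equation}\label{eq:inter}
\EE_{p\in\cB}\sum_{h,k}\big|\widehat{\Delta_ka}\big(p\,\zeta_k(p,h)\big)\big|\gtrsim Y^{d(s+1)}Z^{ds},
\end{equation}
where
\[
\zeta_k(p,h)=\sum_{\omega\in\{0,1\}^s}(-1)^{|\omega|}\xi(h_1-\omega_1pk_1,\dots,h_s-\omega_spk_s).
\]
Hence there are $\tau=\delta^{O(1)}$ and $\gtrsim Y^{ds}$ tuples $k$ for each of which the summand in \eqref{eq:inter} is at least $\tau Y^d$ for $\gtrsim P^dZ^{ds}$ pairs $(p,h)$. Fix such a~$k$.

The function $\widehat{\Delta_ka}$ has Lipschitz constant $O(Y^{d+1})$ and mean square $O(Y^d)$. The set where its modulus is at least $\tau Y^d$ is therefore covered by $O(\tau^{-d-2})$ balls of radius $1/Y$ centred in this set. So there exist $\eta_k$ with $|\widehat{\Delta_ka}(\eta_k)|\geq\tau Y^d$ and a set $\mathcal S$ of $\gtrsim P^dZ^{ds}$ pairs $(p,h)$ such that
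\begin{equation}\label{eq:freq}
\|p\,\zeta_k(p,h)-\eta_k\|\leq1/Y\qquad\text{for }(p,h)\in\mathcal S.
\end{equation}

We now show that $\eta_k$ lies on a major arc. Let $t=2^s$. The term of $\zeta_k$ indexed by $\omega$ is invariant under translation of $(p,h)$ by $v_\omega(r)=(r,\omega_1rk_1,\dots,\omega_srk_s)$, for any $r\in\cO$. Apply \eqref{eq:vn} to the indicator function of~$\mathcal S$, with all $\phi_j=1$ and with the uniform measures on $\{v_\omega(r);|r|\leq P\}$. We obtain $\gtrsim P^{d(t+1)}Z^{ds}$ tuples $(p,h,(r_\omega))$, with $|r_\omega|\leq2P$, such that
\[
(p_J,h_J):=(p,h)+\sum_{\omega\in J}v_\omega(r_\omega)\in\mathcal S\qquad\text{for all }J\subseteq\{0,1\}^s.
\]
The invariance gives $\sum_J(-1)^{|J|}\zeta_k(p_J,h_J)=0$. Multiplying by $\prod_Jp_J$ and using \eqref{eq:freq}, we find
\[
\|R\eta_k\|\leq P^{O(1)}/Y,\qquad\text{where}\quad R=\sum_J(-1)^{|J|}\prod_{J'\neq J}p_{J'}\in\cO.
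\]
As a polynomial in $p$ and the $r_\omega$, the element $R$ is nonzero, since only the term $J=\varnothing$ survives at $p=0$. It thus vanishes for only $O(P^{dt}Z^{ds})$ of our tuples. As $\gamma$ is small, some tuple has $R\neq0$. Taking $q=|\Nm(R)|$, we see that $\eta_k\in\mathfrak M(P^{O(1)};Y)$.

This set of major arcs is covered by $P^{O(1)}$ balls of radius $1/(PY)$ centred in it, and $\widehat{\Delta_ka}$ varies by $O(Y^d/P)$ on each of them. So a single $\eta\in\mathfrak M(P^{O(1)};Y)$ satisfies $|\widehat{\Delta_ka}(\eta)|\geq\tau Y^d/2$ for at least $P^{-O(1)}Y^{ds}$ tuples~$k$. This proves~(1). If $s\geq1$, then
\[
P^{-O(1)}Y^{d(s+2)}\leq\sum_{k\in\fa^s}|\widehat{\Delta_ka}(\eta)|^2=\sum_{k'\in\fa}e(-\eta k')\sum_{k\in\fa^s}\sum_y\Delta_k\Delta_{k'}a(y).
\]
The inner double sum is nonnegative because $s\geq1$. The right-hand side is therefore at most $Y^{d(s+2)}U_{s+1}(a;Y)$, which proves~(2).
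\end{proof}

\section{Locally split values of linear maps}\label{sec:split}

\subsection{Statement}

Let $V$ be a $\Q$-vector space of dimension~$D$, let $\Gamma\subset V$ be a lattice and let $x_0\in V$. Let $r\geq3$. For $1\leq i\leq r$, let $E_i$ be a number field of degree~$d_i$, let $N_i/E_i$ be a finite Galois extension and let $\ell_i:V\to E_i$ be a surjective linear map with $\ell_i(x_0)\neq0$. Put $R=\sum d_i$. Let $\Sigma$ be a finite set of prime numbers containing those that are at most $2R$ and those that ramify in some~$N_i$.

\begin{thm}\label{th:split}
Assume the following.
\begin{enumerate}
\item If $i\neq j$ and $\Ker\ell_j\neq0$, then $\Ker\ell_j\not\subset\Ker\ell_i$. At most one kernel is zero. Any $r-1$ of the kernels have zero intersection.
\item For every prime $l\notin\Sigma$, the map $\ell_i$ sends $x_0+\Gamma\otimes\Z_l$ onto $\cO_{E_i}\otimes\Z_l$.
\item The prime-to-$\Sigma$ part of the ideal $(\ell_i(x_0))$ has trivial Artin symbol in $\Gal(N_i/E_i)^{\ab}$.
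\end{enumerate}
Then every open cone of $V\otimes\R$ containing $x_0$ contains a point $x\in x_0+\Gamma$ such that, for all~$i$, we have $\ell_i(x)\neq0$ and every prime of $E_i$ that divides $\ell_i(x)$ and does not lie above $\Sigma$ splits completely in~$N_i$.
\end{thm}

\subsection{Two counting lemmas}

Let $Y$ be large and let $\cL\asymp\log Y$. We call a smooth function $\varphi$, which may depend on~$Y$, \emph{tame} if it is supported in a fixed compact set and its derivatives of order $j$ are $O_j(\cL^{Aj})$, for some fixed~$A$. An error term is \emph{negligible} if it is $O(Y^{e}\cL^{-A})$ for every~$A$, where $e$ is the rank of the lattice under consideration. Put $z=\exp((\log\cL)^2)$, which exceeds any fixed power of~$\cL$.

\begin{lem}\label{lem:sieve}
Let $\Lambda$ be a translate of a lattice in $\R^e$. For each prime $l\leq z$, let $\Omega_l\subset\Lambda$ be a union of residue classes modulo $l^{e_l}$, of density~$\delta_l$. Assume that $e_l=1$ and $\delta_l\geq1-R/l$, except for a set of primes with $\prod l^{e_l}\leq\cL^{O(1)}$. For tame~$\varphi$, up to a negligible error,
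\[
\sum_{x\in\bigcap\Omega_l}\varphi(x/Y)=\frac{Y^e\int\varphi}{\mathrm{covol}(\Lambda)}\prod_{l\leq z}\delta_l.
\]
\end{lem}

\begin{proof}
We only use that $\varphi$ is bounded with Lipschitz constant $\cL^{O(1)}$, so we may assume that $\varphi\geq0$. Apply inclusion-exclusion to the non-exceptional primes, truncated after $J$ and after $J+1$ primes, where $J=\lfloor\sqrt\cL\rfloor$. This gives an upper and a lower bound. They involve $Y^{o(1)}$ residue classes, of moduli $Y^{o(1)}$, and the sum over each class differs from the corresponding integral by $O(Y^{e-1+o(1)})$. Completing the truncated product costs $O\big(Y^e(\sum_{l\leq z}R/l)^J/J!\big)$, which is $O(2^{-J}Y^e)$.
\end{proof}

Let $N/E$ be a Galois extension of number fields, with maximal abelian subextension $N^\ab/E$, and let $d=[E:\Q]$. Let $q\geq1$ be an integer divisible by the finite part of the conductor of $N^\ab/E$. Let $\fa$ be a fractional ideal and $y_0$ a nonzero element of $\fa$ such that $y_0\fa^{-1}$ is prime to~$q$ and has trivial Artin symbol in $\Gal(N^\ab/E)$. Put $\lambda(y)=\log\Nm(y\fa^{-1})$ if $y\fa^{-1}$ is a prime ideal that splits completely in~$N$, and $\lambda(y)=0$ otherwise.

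\begin{lem}\label{lem:sw}
There exists $\kappa>0$ with the following property. Let $q'\leq\cL^{O(1)}$ be a multiple of~$q$ and let $y_1\in y_0+q\fa$ be such that $y_1\fa^{-1}$ is prime to~$q'$. Let $\varphi$ be tame and supported in a fixed closed ball of $E_\R^*$ centred at~$y_0$. Then, up to a negligible error,
\[
\sum_{y\in y_1+q'\fa}\lambda(y)\varphi(y/Y)=\frac{\kappa\,Y^d\int\varphi}{|(\cO_E/q')^*|}.
\]
\end{lem}

\begin{proof}
We use the Siegel--Walfisz theorem for Hecke characters \cite{Mit56}, in the following form. Let $\chi$ be a unitary Hecke character of~$N$ that is trivial on the diagonal~$\R_{>0}$, with conductor and archimedean parameters of size $(\log x)^{O(1)}$. Then $\sum_{\Nm\mathfrak P\leq x}\chi(\mathfrak P)\log\Nm\mathfrak P$ equals $x$ or~$0$ according as $\chi$ is trivial or not, up to $O(x(\log x)^{-A})$ for every~$A$.

Let $C_{q'}$ be the quotient of the id\`ele class group of $E$ by the finite unit id\`eles congruent to $1$ modulo~$q'$. It is a covering of $C_1$ of degree $|(\cO_E/q')^*|$. Choose a finite id\`ele $\theta$ that generates $\fa$ and is congruent to $y_1$ modulo $q'\fa$. For $u\in E_\R^*$, let $\iota(u)\in C_{q'}$ be the class of $(u\theta)^{-1}$. For a prime $\fp\nmid q'$, let $[\fp]$ be the class of a uniformiser at~$\fp$. The solutions of $\iota(u)=[\fp]$ are exactly the generators of $\fp\fa$ that lie in $y_1+q'\fa$. Our sum is thus $\sum\Phi([\fp])\log\Nm\fp$, taken over the $\fp$ that split completely in~$N$, where $\Phi(c)=\sum_{\iota(u)=c}\varphi(u/Y)$.

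Expand $\Phi([\fp])=\sum_\chi\Phi_\chi(\Nm\fp)\chi(\fp)$, where $\chi$ runs over the characters of the compact group $C_{q'}/\R_{>0}$. The coefficient $\Phi_\chi$ is an integral of $\varphi(u/Y)\overline\chi(\iota(u))$ over a level set of $|\Nm(u)|$. There are $O((q'Q)^{O(1)})$ characters with archimedean parameters at most~$Q$. By integration by parts, we may discard those with parameters larger than a suitable power of~$\cL$. For the others, we replace the sum over $\fp$ with $[N:E]^{-1}$ times the sum over all primes of~$N$, with the character $\chi\circ\Nm_{N/E}$. The primes of degree greater than~$1$ are negligible.

By partial summation, only the $\chi$ with $\chi\circ\Nm_{N/E}=1$ contribute. These are the characters of $\Gal(N^\ab/E)$. For them, $\chi(\iota(u))$ depends only on the signs of $u$ and on $y_1$ modulo $q\fa$. On the support it therefore equals $\chi(y_0\fa^{-1})=1$, so that $\Phi_\chi=\Phi_1$. The main term is thus $[N:N^\ab]^{-1}\int_0^\infty\Phi_1(x)\,dx$. Unfolding this integral gives the stated expression, the factor $|(\cO_E/q')^*|^{-1}$ coming from the normalisation of the Haar measure on $C_{q'}/\R_{>0}$.
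\end{proof}

\subsection{Proof of Theorem~\ref{th:split}}

Let $Z\to\infty$ and $\cL=\log Z$. If one of the $\ell_i$ is injective, we may assume that it is~$\ell_1$.

\step{1}{Choice of the weights.}

Put $y_i=\ell_i(x_0)$ and let $\fa_i$ be the $\Sigma$-part of the ideal $(y_i)$. Let $q$ be an integer with set of prime factors $\Sigma$ that is divisible by the finite parts of the conductors of the $N_i^\ab/E_i$. After multiplying $\Gamma$ by a power of~$q$, we have $\ell_i(\Gamma)\subset q\fa_i$ for all~$i$.

Let $\sigma_i=\sigma(2r,d_i)$ be as in Proposition~\ref{prop:concat}. Order the pairs $(i,j)$ with $1\leq j\leq\sigma_i$ lexicographically. Put $P_{11}=\cL^{A_0}$ and let each subsequent $P_{ij}$ be the $A_0$-th power of its predecessor. Here $A_0$ is a constant, large in terms of $r$, $D$ and the~$d_i$. Put $Y_i=Z/\prod_jP_{ij}$.

Fix a small $\epsilon>0$ and a much smaller $\epsilon'>0$. Let $\cP_{ij}$ be the set of $p\in1+q\cO_{E_i}$ with $|p-P_{ij}|\leq\epsilon'P_{ij}$ that generate a prime ideal of degree~$1$ splitting completely in~$N_i$. Distinct elements of $\cP_{ij}$ generate distinct ideals, as $\epsilon'$ is small. Lemma~\ref{lem:sw}, applied at scale $P_{ij}$ with $y_0=1$, shows that
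\begin{equation}\label{eq:many}
|\cP_{ij}|\gg P_{ij}^{d_i}/\log\cL.
\end{equation}
Let $T_{ij}$ be the operator $T$ attached to $\cP_{ij}$.

Let $\varphi_i:E_{i,\R}\to[0,1]$ be smooth, supported in $|u-y_i|\leq\epsilon$ and equal to $1$ on $|u-y_i|\leq\epsilon/2$. Let $\lambda_i$ and $\kappa_i$ be as in Lemma~\ref{lem:sw}. On $y_i+q\fa_i$, define
\[
a_i(y)=\lambda_i(y)\varphi_i(y/Y_i),\qquad a_i^\sharp(y)=\kappa_i^\sharp\,\varphi_i(y/Y_i)\,\mathbf 1\big[\Nm(y\fa_i^{-1})\text{ has no prime factor}\leq z\big].
\]
Here $\kappa_i^\sharp=\kappa_i\,\mathrm{covol}(\fa_i)\prod(1-1/\Nm\fp)^{-1}$, the product being over the primes of $E_i$ above the prime numbers $l\leq z$. Note that $1\ll\kappa_i^\sharp\ll\cL$.

By Lemmas~\ref{lem:sieve} and~\ref{lem:sw}, the sum of $a_i-a_i^\sharp$ against a tame weight over a class modulo $q'\fa_i$ is negligible if $q\mid q'$ and $q'\leq\cL^{O(1)}$. (Both functions vanish on the classes that are not prime to~$q'$.) On the support of these functions, a character on a major arc is the product of a periodic character and of a tame weight. Hence, for any fixed $A$ and~$A'$,
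\begin{equation}\label{eq:major}
\widehat{a_i}(\eta)-\widehat{a_i^\sharp}(\eta)\ll Y_i^{d_i}\cL^{-A'}\qquad\text{for }\eta\in\mathfrak M(\cL^A;Y_i).
\end{equation}

Put $F_i=T_{i1}\cdots T_{i\sigma_i}a_i$ and $F_i^\sharp=T_{i1}\cdots T_{i\sigma_i}a_i^\sharp$, and consider
\[
\mathcal N=\sum_{x\in x_0+\Gamma}\prod_iF_i(\ell_i(x)),\qquad\mathcal N^\sharp=\sum_{x\in x_0+\Gamma}\prod_iF_i^\sharp(\ell_i(x)).
\]
The functions $F_i$ and $F_i^\sharp$ are supported in $|y-Zy_i|\leq2\epsilon Z$. As the $\ell_i$ are jointly injective, any $x$ that contributes to $\mathcal N$ lies in the given cone if $\epsilon$ is small. Moreover $\ell_i(x)\fa_i^{-1}$ is then a product of primes that split completely in~$N_i$. It thus suffices to prove that $\mathcal N>0$.

\step{2}{The lower bound $\mathcal N^\sharp\geq Z^D/\cL$.}

Expand $\mathcal N^\sharp$ as a sum of nonnegative terms indexed by the tuples $(p_{ij})\in\prod\cP_{ij}$. In at least half of these tuples, the prime numbers $\Nm(p_{ij})$ are pairwise distinct. Fix such a tuple and put $\pi_i=\prod_jp_{ij}$. We keep only the $x$ with $|x-Zx_0|\leq\epsilon'Z$, for which $\varphi_i(\ell_i(x)/(\pi_iY_i))=1$. Among these, we must count the $x$ such that each $\ell_i(x)\pi_i^{-1}\fa_i^{-1}$ is integral and prime to all $l\leq z$. The congruence modulo $q\fa_i$ is then automatic, since $\pi_i\equiv1\bmod q$.

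Let $\delta_l$ be the density of this condition at~$l$. For $l\in\Sigma$ we have $\delta_l=1$. If $l\notin\Sigma$ is not one of the $\Nm(p_{ij})$, then $\delta_l\geq1-R/l$ by~(2).

Suppose that $l=\Nm(p_{ij})$. Composing the $\ell_{i'}$ with the embeddings of the $E_{i'}$ into $\overline\Q$ gives $R$ linear forms. They are pairwise non-proportional, because the $\ell_{i'}$ are surjective and have distinct kernels. As $l$ is large, they remain so modulo a prime above~$l$. The condition $p_{ij}\mid\ell_i(x)$ defines the hyperplane modulo $l$ on which one of these forms vanishes. Each of the other $R-1$ forms vanishes on a proportion at most $1/l$ of this hyperplane, and $p_{ij}^2\mid\ell_i(x)$ has relative density~$1/l$. Hence $\delta_l\geq l^{-1}(1-R/l)\geq1/(2l)$.

Lemma~\ref{lem:sieve} and \eqref{eq:many} now give
\[
\mathcal N^\sharp\gg Z^D(\log z)^{-2R}\prod_{i,j}|\cP_{ij}|P_{ij}^{-d_i}\gg Z^D(\log\cL)^{-O(1)}.
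\]

\step{3}{Reduction to a Gowers norm.}

Suppose, for a contradiction, that $|\mathcal N-\mathcal N^\sharp|\geq Z^D/\cL$. A nonzero ideal of norm $Z^{O(1)}$ is divisible by at most $\cL$ elements of~$\cP_{ij}$. After dividing $a_i$ and $a_i^\sharp$ by $\cL^{\sigma_i+2}$, we may therefore assume that these functions, their difference and all their successive transforms are $1$-bounded. By telescoping, there are an index~$i$ and functions $F_j'\in\{F_j,F_j^\sharp\}$ such that
\begin{equation}\label{eq:tele}
\Big|\sum_{x\in x_0+\Gamma}(F_i-F_i^\sharp)(\ell_i(x))\prod_{j\neq i}F_j'(\ell_j(x))\Big|\geq Z^D\cL^{-A_1},
\end{equation}
where $A_1$ does not depend on~$A_0$. For $1\leq j\leq\sigma_i+1$, put $g_j=T_{ij}\cdots T_{i\sigma_i}(a_i-a_i^\sharp)$ and $Z_j=Z/\prod_{j'<j}P_{ij'}$. Thus $g_1=F_i-F_i^\sharp$ and $g_{\sigma_i+1}=a_i-a_i^\sharp$. We claim that
\begin{equation}\label{eq:claim}
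U_{\sigma_i}(g_2;Z_2)\geq P_{i1}^{-C}.
\end{equation}
For each $j\neq i$ with $\Ker\ell_j\neq0$, fix $w_j\in\Gamma\cap\Ker\ell_j$ with $\ell_i(w_j)\neq0$, using~(1).

Assume first that no $\ell_j$ with $j\neq i$ is injective. The $j$-th factor in \eqref{eq:tele} is invariant under~$w_j$, and so is the indicator function of $x_0+\Gamma$. The product over $j\neq i$ is supported in $|x|\ll Z$, by~(1). We add constant factors so as to have $t=2r$. Proposition~\ref{prop:concat}, applied on $\Lambda=\Z x_0+\Gamma$, then gives~\eqref{eq:claim}.

Assume now that $\ell_1$ is injective and $i\neq1$. Identify $V$ with $E_1$ by $\ell_1$, put $P=P_{11}$ and write $F_1'=T_{11}b$. Let $G$ be the product of the indicator function of $x_0+\Gamma$ with all the factors of \eqref{eq:tele} other than~$F_1'$. It is supported in $|x|\ll Z$. The sum in \eqref{eq:tele} is $\sum_{y\in\fa_1}b(y)\sum_{p\in\cP_{11}}G(py)$, so the Cauchy--Schwarz inequality gives
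\[
\sum_{p,p'\in\cP_{11}}\Big|\sum_{y\in\fa_1}G(py)\overline{G(p'y)}\Big|\gg\cL^{-2A_1}Z^DP^D.
\]
Fix also a nonzero $w_i\in\Ker\ell_i$, and scale all the $w_j$ so that $\cO_{E_1}w_j\subset\Gamma\cap\fa_1$. Call $(p,p')$ \emph{bad} if $\ell_i(pw_j/p')=0$ for some $j\neq1$. For given $p'$, this confines $p$ to fewer than $r$ proper subspaces, so there are $O(P^{2D-1})$ bad pairs. Each inner sum is $O((Z/P)^D)$. As $A_0$ is large, some pair that is not bad has an inner sum $\gg\cL^{-2A_1}(Z/P)^D$.

In this sum, isolate the factor $g_1(\psi(y))$, where $\psi(y)=\ell_i(py)$. The other factors of $G(py)$ are invariant under the vectors $p^\#w_j$ with $j\neq1,i$. The factors of $G(p'y)$ are invariant under the vectors $p'^\#w_j$ with $j\neq1$. The two indicator functions are invariant under all of these vectors. The vectors have size $P^{O(1)}$, and their images under $\psi$ are nonzero elements of $\fa_i$ of size $P^{O(1)}$. Since $P_{i1}\geq P^{A_0}$, Proposition~\ref{prop:concat} applies on $\Lambda=\fa_1$ to $g_1=T_{i1}g_2$. This gives~\eqref{eq:claim} again.

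\step{4}{Descent to the major arcs.}

Let $2\leq j\leq\sigma_i$ and suppose that $U_{\sigma_i+2-j}(g_j;Z_j)\geq P_{i,j-1}^{-C}$. As $P_{ij}=P_{i,j-1}^{A_0}$, this lower bound is at least $P_{ij}^{-\gamma}$. So Proposition~\ref{prop:lower} applies to $g_j=T_{ij}g_{j+1}$. If $j<\sigma_i$, it gives the same inequality with $j+1$ in place of~$j$. If $j=\sigma_i$, it gives $\eta\in\mathfrak M(\cL^{O(1)};Y_i)$ with $|\widehat{g_{\sigma_i+1}}(\eta)|\geq\cL^{-O(1)}Y_i^{d_i}$. Starting from~\eqref{eq:claim}, we thus contradict~\eqref{eq:major}. Hence $|\mathcal N-\mathcal N^\sharp|<Z^D/\cL$ for large~$Z$, and $\mathcal N>0$ by Step~2.\qed

\section{Fibration theorem for closed points}\label{sec:fib}

The next theorem makes no assumption on the arithmetic of the fibres.

\begin{thm}\label{th:fib}
Let $f:X\to\PP^1_k$ be a fibration satisfying $(\mathrm D_n)$ and let $H\subset\PP^1_k$ be a Hilbert subset. Let $(F_v,x_v)$ be an adelic point of degree~$n$ orthogonal to $\Br(X)$ and let $S$ be a finite set of places. There exist a closed point $c\in H$ of degree~$n$ with smooth fibre, a point $x'\in X_c(\A_{k(c)})^{\Br(X_c)}$ and, for $v\in S$, isomorphisms $k(c)\otimes_kk_v\simeq F_v$ under which $(x'_w)_{w|v}$ is arbitrarily close to~$x_v$.
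\end{thm}

\begin{proof}
We are free to enlarge~$S$.

\step{1}{Brauer classes and integral models.}

By \cite{GHS03}, the variety $X$ is rationally connected and every fibre of $f$ has a component of multiplicity~$1$. The Brauer groups of $X$ and of the generic fibre are finite modulo constant classes. Choose a dense open $U\subset\PP^1_k$ over which $f$ is smooth, and a finite subgroup $A\subset\Br(f^{-1}(U))$ that generates the Brauer group of the generic fibre modulo constants. Shrink $U$ so that $M=\PP^1_k\setminus U$ contains at least $n+2$ rational points. Choose the coordinate $t$ so that $\infty\in U$, and let $a_m\in k(m)$ be the value of $t$ at $m\in M$. By \cite[Proposition~4.1]{HW16}, after shrinking $H$ we have $H\subset U\setminus\{\infty\}$, and $A$ generates $\Br(X_c)$ modulo constants for all $c\in H$.

Let $M'\subset M$ consist of the non-split locus and of the rational points of~$M$. For $m\in M$, choose a component $D_m$ of $X_m$ of multiplicity~$1$, geometrically irreducible if $m\notin M'$. Choose a finite abelian extension $\mathcal E_m/k(D_m)$, with group~$G_m$, such that the residue $\partial_m\alpha$ along $D_m$ of every $\alpha\in A$ is a character of~$G_m$. Let $L_m$ and $K_m$ be the algebraic closures of $k(m)$ in $k(D_m)$ and in~$\mathcal E_m$. Let $G_m^0$ be the kernel of $G_m\to\Gal(K_m/L_m)$. Embed all the $K_m$ into a finite Galois extension $N/k$.

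Enlarge $S$ so that it contains the archimedean places, those that ramify in $N$ and those that divide~$|A|$, and so that the data spread out as follows. The morphism $f$ extends to a flat morphism $\mathscr X\to\PP^1_{\cO_S}$, with $\mathscr X$ smooth and proper over the ring $\cO_S$ of $S$-integers. The closure of $M\cup\{\infty\}$ is \'etale over~$\cO_S$. The group $A$ extends to $f^{-1}(\mathscr U)$, where $\mathscr U$ is the complement of the closure of~$M$. Each $D_m$ has a dense open subset with a model $\mathscr D_m$, contained in the smooth locus of~$f$ and smooth over $\cO_{L_m,S}$, on which $\mathcal E_m$ is unramified.

By the Lang--Weil estimates and the geometric Chebotarev theorem \cite[Lemma~1.2]{Eke90}, we may also assume, as in \cite[proof of Theorem~4.1, Step~2]{HWW22}, that:
\begin{itemize}
\item[(a)] the fibres of $f$ over the closed points of $\mathscr U$ have smooth rational points;
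\item[(b)] the fibre of $\mathscr D_m$ over any prime of $\cO_{L_m,S}$ has a rational point, and if this prime splits completely in $K_m$, every element of $G_m^0$ is the Frobenius at such a point.
\end{itemize}
In particular $X(k_v)\neq\varnothing$ for $v\notin S$. Finally, we may assume that $\Br(X)$ is generated by constants and by classes of $\Br(\mathscr X)$. We can then change $(F_v,x_v)$ at will for $v\notin S$ without losing orthogonality.

\step{2}{Local conditions that force $c$ to lie in $H$.}

Choose a connected Galois cover of a dense open subset of $\PP^1_k$, with group~$\Delta$, that dominates the covers defining~$H$. Let $\tau\in\Delta$. By Chebotarev's theorem for schemes of finite type over~$\Z$, there are infinitely many places $v$ for which some rational point of the reduction of $\mathscr U\setminus\{\infty\}$ modulo~$v$ has Frobenius conjugate to~$\tau$. Pick such a $v\notin S$, a different one for each~$\tau$. Set $F_v=k_v^n$ and, using~(a), let the first component of $x_v$ lie above a lift of that point. At one more place outside~$S$, take for $F_v$ a field of degree~$n$ and for $x_v$ any point. Add all these places to~$S$.

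Suppose that a divisor $c$ of degree~$n$ is close to $f(x_v)$ at these places. It is then a closed point. Its decomposition group meets every conjugacy class of~$\Delta$, hence equals $\Delta$ by Jordan's lemma. So $c\in H$.

\step{3}{The formal lemma in degree $n$.}

Let $X^0=f^{-1}(U\setminus\{\infty\})$. Let $A^0\subset\Br(X^0)$ be the finite group generated by $A$ and by the classes $f^*\Cores_{k(m)/k}(a_m-t,\chi)$, for $m\in M$ and $\chi$ a character of $\Gal(N/k(m))$. Enlarge $S$ so that, for $v\notin S$, the group $A^0\cap\Br(X)$ vanishes on $X(F_v)$ and $A^0$ vanishes at some point $o_v\in X^0(k_v)$. Move $x_v$ slightly so that $x_v\in X^0(F_v)$ for $v\in S$. The character
\[
\mathrm{ev}_S:A^0\to\Q/\Z,\qquad\alpha\mapsto\sum_{v\in S}\inv_v\Cores_{F_v/k_v}\alpha(x_v)
\]
vanishes on $A^0\cap\Br(X)$.

By \cite[Th\'eor\`eme~2.1.1]{Har94}, a class of $\Br(X^0)$ that does not lie in $\Br(X)$ takes a nonzero value on $X^0(k_v)$ for infinitely many~$v$. Consider the characters of $A^0$ that arise from points of $X^0(k_v)$ for infinitely many~$v$. By duality, they generate a group that contains~$\mathrm{ev}_S$. So $-\mathrm{ev}_S$ is a sum of evaluations at points $y_v\in X^0(k_v)$, for finitely many distinct $v\notin S$. At these places, put $F_v=k_v^n$ and $x_v=(y_v,o_v,\dots,o_v)$, and add them to~$S$. We now have $\mathrm{ev}_S=0$.

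After another small perturbation, $t(x_v)$ generates the $k_v$-algebra $F_v$ for each $v\in S$. Let $g_v\in k_v[t]$ be its characteristic polynomial. By the projection formula, the vanishing of $\mathrm{ev}_S$ implies that
\begin{equation}\label{eq:recS}
\sum_{u\mid v,\ v\in S}\inv_u(g_v(a_m),\chi)=0
\end{equation}
for all $m\in M$ and all characters $\chi$ of $\Gal(N/k(m))$. Here $u$ runs over places of~$k(m)$.

\step{4}{Application of Theorem~\ref{th:split}.}

Choose pairwise distinct places $v_m\notin S$, for $m\in M$, that split completely in~$N$. Choose a place $u_m\mid v_m$ of~$k(m)$ and a monic linear polynomial $g_{v_m}\in\cO_{v_m}[t]$ such that $g_{v_m}(a_m)$ is a uniformiser at~$u_m$.

Let $V$ be the space of polynomials in $k[t]$ of degree at most~$n$. For $m\in M'$, consider the map $\ell_m:V\to k(m)$, $g\mapsto g(a_m)$, and the extension $N/k(m)$. By $(\mathrm D_n)$, the $\ell_m$ are surjective and at most one is injective. If $\deg(m)\leq n$, the minimal polynomial of $a_m$ lies in $\Ker\ell_m$ and in no other kernel. As $M'$ contains $n+2$ rational points, hypothesis~(1) of Theorem~\ref{th:split} holds.

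Let $\Sigma$ be a set of primes as in that theorem, containing the primes below $S$ and below the~$v_m$. Put $g_v=1$ at the remaining places above~$\Sigma$. Let $\Gamma$ be the lattice of elements of $V$ with coefficients in $Q\cO_k$, where $Q$ is a high power of $\prod_{l\in\Sigma}l$. By the Chinese remainder theorem, there is a coset $g_0+\Gamma$, integral outside~$\Sigma$, whose elements are close to $g_v$ at all $v$ above~$\Sigma$. This coset meets any given narrow open cone around $(g_v)_{v\mid\infty}$, so we may take $g_0$ in such a cone. Hypothesis~(2) holds because $\cO_S[a_m]=\cO_{k(m),S}$.

Any $g\in g_0+\Gamma$ in the cone has $S$-integral coefficients and satisfies \eqref{eq:recS} in place of the~$g_v$. By global reciprocity, for all $m\in M$,
\begin{equation}\label{eq:rec}
\sum_{u\nmid S}\ord_u(g(a_m))\,\Fr_u=0\quad\text{in }\Gal(N/k(m))^\ab.
\end{equation}
A place $u\nmid S$ above $\Sigma$ either splits completely in $N$ or does not divide $g(a_m)$. So \eqref{eq:rec} for $g_0$ gives hypothesis~(3). Theorem~\ref{th:split} therefore provides such a $g$ for which, in addition,
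\begin{equation}\label{eq:good}
\text{for $m\in M'$, every place $u\nmid S$ dividing $g(a_m)$ splits completely in $N$.}
\end{equation}

Let $c$ be the zero locus of $g$ in $\A^1_k$. For $v\in S$, the polynomial $g$ has a root in $F_v$ close to $t(x_v)$, which generates~$F_v$. By Step~2, the divisor $c$ is a closed point of degree~$n$ of~$H$, and we obtain isomorphisms $k(c)\otimes_kk_v\simeq F_v$. As $f$ is smooth at~$x_v$, the implicit function theorem gives points $(x'_w)_{w\mid v}$ of $X_c$ close to~$x_v$. As $\mathrm{ev}_S=0$, they satisfy
\begin{equation}\label{eq:sumS}
\sum_{w\mid S}\inv_w\alpha(x'_w)=0\qquad\text{for all }\alpha\in A.
\end{equation}

\step{5}{The remaining local points and their invariants.}

For $m\in M$ and a place $u$ of $k(m)$ above a place $v\notin S$, put $i_u=\ord_u(g(a_m))-\ord_v(g)$, where $\ord_v(g)$ is the least valuation of a coefficient of~$g$. This is the intersection multiplicity at $u$ of the closures of $c$ and of $m$ in $\PP^1_{\cO_S}$. Note that $i_{u_m}=1$.

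If $i_u>0$, then $L_m$ has a place of degree~$1$ over~$u$. This follows from \eqref{eq:good} if $m\in M'$, and from $L_m=k(m)$ otherwise. By~(b), we can choose a point $\xi_u$ of $\mathscr D_m$ above $u$ with the same residue field $\mathbf F_u$ as~$u$. We claim that
\begin{equation}\label{eq:frob}
\sum_{u\nmid S}i_u\Fr_{\xi_u}\in G_m^0.
\end{equation}
For $m\in M'$, every term lies in $G_m^0$ by~\eqref{eq:good}. For $m\notin M'$, the image of the sum in $\Gal(K_m/k(m))$ is $\sum i_u\Fr_u$. If $\ord_v(g)>0$, then $v$ splits completely in~$N$, by \eqref{eq:good} applied to a rational point of~$M'$. We may therefore replace $i_u$ with $\ord_u(g(a_m))$ in this image, which then vanishes by~\eqref{eq:rec}. This proves the claim. As $u_m$ splits completely in~$N$, property~(b) allows us to modify $\xi_{u_m}$ so that the sum \eqref{eq:frob} vanishes. We do so for every $m\in M$.

Let $w\nmid S$ be a place of $k(c)$. If $c$ reduces modulo $w$ to a point of~$\mathscr U$, then (a) and Hensel's lemma give a point $x'_w\in X_c(k(c)_w)$. The group $A$ vanishes at it, since $\Br(\cO_w)=0$. Otherwise $c$ reduces to a place $u$ of $k(m)$ with $i_u>0$, for some $m\in M$; we write $w\to u$. We then lift $\xi_u$, viewed as an $\mathbf F_w$-point, to a point $x'_w\in X_c(k(c)_w)$. Let $n_w$ be the valuation at $w$ of the value at $c$ of a local equation of the closure of~$m$. By \cite[Corollaire~2.4.3]{Har94},
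\[
\inv_w\alpha(x'_w)=n_w[\mathbf F_w:\mathbf F_u]\,(\partial_m\alpha)(\Fr_{\xi_u})\qquad\text{for }\alpha\in A.
\]
Computing the intersection multiplicity on the normalisation of the closure of $c$ gives $\sum_{w\to u}n_w[\mathbf F_w:\mathbf F_u]=i_u$. With \eqref{eq:sumS}, we obtain
\[
\sum_w\inv_w\alpha(x'_w)=\sum_{m\in M}(\partial_m\alpha)\Big(\sum_ui_u\Fr_{\xi_u}\Big)=0
\]
for all $\alpha\in A$. Since $c\in H$, the adelic point $x'$ is orthogonal to $\Br(X_c)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Statements}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Theorem~\ref{th:fib} to the given Hilbert subset and approximate $x'$ by a point of $X_c(k(c))$. This proves~(1). Assertion~(2) is the case where $F_v=k_v^n$ and $x_v$ is diagonal.

For~(3), let $X^{(n)}$ be a smooth proper model of $\Sym^nX$. Let $W$ be a dense open subset common to $X^{(n)}$ and $\Sym^nX$ over which the universal zero-cycle $W'\to W$ is finite \'etale. For $\alpha\in\Br(X)$, let $\alpha^{(n)}\in\Br(W)$ be the corestriction of the pull-back of $\alpha$ by $W'\to X$. As $X$ is proper, this pull-back is unramified at every discrete valuation of $k(W')$ trivial on~$k$. Residues commute with corestriction \cite[Proposition~1.1.2]{CTSD94}, so $\alpha^{(n)}\in\Br(X^{(n)})$.

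The variety $X^{(n)}$ is rationally connected, so its Brauer--Manin set is open. Any point of this set can therefore be approximated by another one whose components all lie in~$W$. The fibres of $W'\to W$ above these components form an adelic point of degree~$n$ of $X$ orthogonal to $\Br(X)$. The closed point given by~(1) defines the required rational point of~$W$.
\end{proof}

\begin{cor}\label{cor:homog}
Let $f:X\to\PP^1_k$ be a fibration whose generic fibre is birationally equivalent to a homogeneous space of a connected linear algebraic group, with connected geometric stabilisers. The conclusions of Theorem~\ref{th:main} hold for every $n$ for which $(\mathrm D_n)$ is satisfied.
\end{cor}

\begin{proof}
All but finitely many closed fibres are smooth proper models of such homogeneous spaces. These satisfy Conjecture~\ref{conj:ct} over any number field, by Borovoi's theorem \cite{Bor96}.
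\end{proof}

\subsection{Examples}

Let $K$ be any nonzero \'etale $k$-algebra. Let $P\in k[t]$ be a nonzero polynomial whose distinct irreducible factors have degree at most~$n$, except possibly one of degree $n+1$. Let $X$ be a smooth projective model of
\[
\Nm_{K/k}(x)=P(t)
\]
on which $t$ extends to a morphism. The generic fibre is birationally a torsor under a torus, and the non-split fibres lie over $\infty$ and over the zeros of~$P$. So Corollary~\ref{cor:homog} applies: if $X(\A_k)^{\Br(X)}\neq\varnothing$, the equation has a solution in an extension of $k$ of degree~$n$. This holds however large $[K:k]$ and $\deg(P)$ are.

Similarly, consider a conic bundle surface whose degenerate fibres lie over any number of points of degree at most~$3$ and over at most one point of degree~$4$. If its Brauer--Manin set is nonempty, it has a closed point of degree~$3$. The results of \cite{Sal88} and \cite{CTC79} provide a point of odd degree, with a bound that grows linearly with the number of degenerate geometric fibres.

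\subsection{Further comments}

Condition $(\mathrm D_n)$ enters only through Theorem~\ref{th:split}. With two points of degree $n+1$, two of the maps $\ell_m$ would be bijective, and Step~3 of its proof would lack a direction along which to take differences. With a point of larger degree, $\ell_m$ would not be surjective. Our argument gives nothing in either situation.

\end{document}
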